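\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conv}[theorem]{Convention}

\newcommand{\on}{\operatorname}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\age}{\on{age}}

\title[Orbifold GW invariants and elliptic curves]{Orbifold Gromov-Witten invariants and elliptic curves on Calabi-Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be a non-uniruled smooth projective variety with an involution, and let $R$ be the divisorial part of the fixed locus. We prove that $Z$ is covered by elliptic curves on which the involution acts as $-1$ if and only if $K_Z-\epsilon R$ is not pseudo-effective for any $\epsilon>0$. In particular, in every dimension, a Calabi-Yau variety that is birationally a double cover of a uniruled variety is covered by elliptic curves, as predicted by a conjecture of Lang. For a Calabi-Yau manifold with big $R$, we prove that any two points are joined by a chain of rational and elliptic curves, so the Kobayashi pseudodistance vanishes. We also treat automorphisms of odd prime order. The curves come from a non-vanishing theorem for genus zero Gromov-Witten invariants of the quotient stack.
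\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We work over $\mathbb C$. Given a smooth pair $(X,D)$, a map from a curve to the root stack $X_{D,r}$ records the contact orders along $D$ modulo $r$ \cite{Cadman}. When $r$ is large compared with the degree of the curve, no information is lost. In this range the Gromov-Witten invariants of $X_{D,r}$ recover the relative invariants of $(X,D)$, by Abramovich-Cadman-Wise \cite{ACW} in genus zero and by Tseng-You \cite{TY} in all genera.

In this paper $r$ is fixed and the degree is arbitrary. If $D$ is the branch divisor of a cyclic cover $Z\to X$ of degree $r$, then contacts of order $r$ disappear on $Z$. Genus zero invariants of $X_{D,r}$ with few orbifold marked points therefore count curves of small genus on $Z$. We prove that some of these invariants are nonzero.

\subsection{Orbifold Gromov-Witten Invariants of Cyclic Quotients}

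Let $Z$ be a smooth projective variety of dimension $n$, and let $\sigma$ be an automorphism of $Z$ of prime order $r$. We write
\[
\cX=[Z/\langle\sigma\rangle],\qquad X=Z/\langle\sigma\rangle .
\]
Let $R\subset Z$ be the union of the codimension one components of the fixed locus, and let $D\subset X$ be its image. Away from the other components of the fixed locus, $\cX$ is the root stack $X_{D,r}$. We identify $K_Z$ with the class $K_X+(1-\frac1r)D$ from which it is pulled back.

\begin{conv}\label{convention}
We assume that $\sigma$ acts on the normal bundle of $R$ by $\zeta=e^{2\pi i/r}$. This is automatic for $r=2$. After replacing $\sigma$ by a power, it also holds when $R$ is connected or $K_Z$ is trivial.
\end{conv}

A component of the inertia stack of $\cX$ corresponds to a component of the fixed locus of $\sigma^s$, with $0\leq s\leq r-1$. We call $s$ its \emph{monodromy}. An \emph{insertion} is a homogeneous Chen-Ruan cohomology class supported on one such component. It is \emph{twisted} if $s\neq 0$. We use the genus zero invariants
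\begin{align}\label{invariant}
\left\langle \tau_k(\pt),\gamma_1,\ldots,\gamma_m\right\rangle_\beta:=
\int_{[\overline M_{0,m+1}(\cX,\beta)]^{\on{vir}}}\psi_0^k\,\on{ev}_0^*(\pt)\prod_{i=1}^m\on{ev}_i^*(\gamma_i),
\end{align}
where $\beta\in H_2(X,\mathbb Q)$ and $\pt$ is the class of a general point. The invariant is \emph{primary} if $k=0$. See \cite{AGV} and \cite{Tseng} for the foundations.

\subsection{Relations and Questions}

Lang \cite{Lang} conjectured that a projective variety which is not of general type is the Zariski closure of the union of its rational curves and of the nonconstant rational images of abelian varieties in it. Kobayashi \cite{Kobayashi} asked whether the pseudodistance that bears his name vanishes identically when the canonical class is trivial.

Both statements hold for projective K3 surfaces, which are covered by elliptic curves by a theorem of Bogomolov and Mumford \cite{MM}. The pseudodistance vanishes for large classes of hyperk\"ahler manifolds \cite{KLV}. Much less is known for Calabi-Yau manifolds of dimension at least three that have no fibration. The standard example is a Calabi-Yau double cover of $\mathbb P^n$, which is covered by the elliptic curves lying over multitangent lines of the branch divisor; see Voisin \cite{Voisin}. That construction uses the explicit geometry of lines. We are led to two questions.

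\begin{question}\label{question-1}
When is a variety with an automorphism of finite order covered by invariant curves of small genus?
\end{question}

\begin{question}\label{question-2}
When do such curves connect any two points?
\end{question}

We answer the first question for involutions acting as $-1$ on elliptic curves, and give a sufficient condition for odd prime order. We answer the second question for a class of Calabi-Yau manifolds that contains all Calabi-Yau double covers of Fano manifolds. Throughout, the genus of a curve in $Z$ is its geometric genus.

\subsection{Involutions}

\begin{theorem}\label{main-theorem}
Let $Z$ be a non-uniruled smooth projective variety and let $\sigma$ be an involution of $Z$. The following are equivalent.
\begin{enumerate}[(i)]
\item $K_Z-\epsilon R$ is not pseudo-effective for any $\epsilon>0$.
\item Some primary invariant (\ref{invariant}) with exactly four twisted insertions is nonzero.
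\item A general point of $Z$ lies in the image of a nonconstant map $u:E\to Z$, where $E$ is an elliptic curve and $u\circ(-1)=\sigma\circ u$.
\end{enumerate}
\end{theorem}

Theorem \ref{main-theorem} gives the following cases of Lang's conjecture.

\begin{corollary}\label{corollary-CY}
Let $Y$ be a projective variety with canonical singularities. Then $Y$ is covered by elliptic curves in each of the following cases.
\begin{enumerate}[(a)]
\item $K_Y\equiv 0$, and some involution of $Y$ fixes a divisor pointwise.
\item $K_Y\sim 0$, and $Y$ has a rational map of degree two onto a uniruled variety.
\end{enumerate}
\end{corollary}

Case (b) includes every Calabi-Yau variety that is birational to a hypersurface $y^2=f(x_1,\ldots,x_n)$, with no condition on the degree or the singularities of $f$.

\begin{corollary}\label{corollary-big}
Let $Z$ be a smooth projective variety with an involution such that $R$ is big. Then $Z$ is of general type if and only if it is not covered by curves of genus at most one.
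\end{corollary}

\subsection{Automorphisms of Odd Order}

For an odd prime $r$, let $C_r$ be the smooth projective model of the curve $y^r=t(t-1)$. It has genus $(r-1)/2$.

\begin{theorem}\label{theorem-odd}
Let $Z$ be a non-uniruled smooth projective variety, and let $\sigma$ be an automorphism of odd prime order $r$ satisfying Convention \ref{convention}. Suppose that $K_Z-\epsilon R$ is not pseudo-effective for any $\epsilon>0$. Then some primary invariant (\ref{invariant}) with exactly three twisted insertions, of monodromies $1$, $1$ and $r-2$, is nonzero. Moreover, there is a dominant rational map
\[
C_r\times B\dashrightarrow Z,\qquad \dim B=n-1.
\]
\end{theorem}

For $r=3$, the variety $Z$ is thus covered by images of the elliptic curve with $j$-invariant $0$.

\begin{remark}
The monodromies $1,1,r-2$ are the orbifold counterparts of the contact orders $1,1,-2$ in the relative theory of Fan-Wu-You \cite{FWY}.
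\end{remark}

\subsection{Chains of Elliptic Curves}

\begin{theorem}\label{theorem-chains}
Let $Z$ be a smooth projective variety with $K_Z\equiv 0$ and let $\sigma$ be an involution of $Z$. Suppose that $R$ is big, or that $X$ is smooth and rationally connected. Then any two points of $Z$ are joined by a connected curve whose components have genus at most one. In particular, the Kobayashi pseudodistance of $Z$ vanishes identically.
\end{theorem}

\begin{example}
Let $X$ be any Fano manifold and let $D\in|-2K_X|$ be any smooth divisor. Theorems \ref{main-theorem} and \ref{theorem-chains} apply to the double cover branched along $D$. They also apply to every Calabi-Yau manifold of Picard number one that has an involution fixing a divisor. If $-K_X=2L$ and $D\in|3L|$ is smooth, then Theorem \ref{theorem-odd} covers the cyclic triple cover by elliptic curves.
\end{example}

The proofs of Theorems \ref{main-theorem} and \ref{theorem-odd} have three steps.

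The minimal model program and a recent theorem of Xu \cite{Xu} give a rational curve in $X$ which is transverse to $D$ and avoids the singularities. Its preimage in $Z$ may have large genus.

From this curve we obtain a nonzero invariant (\ref{invariant}) in which $k$ is large relative to the monodromies. The argument is an orbifold and descendant version of the minimal degree argument of Koll\'ar \cite{Kollar98} and Ruan \cite{Ruan}.

The topological recursion relation then exchanges each power of $\psi_0$ for a collision of orbifold marked points, until at most four of them remain.

The last step plays the role of bend-and-break for twisted curves, for which see \cite{CT09}. We work with virtual classes because an actual degeneration can acquire twisted nodes on fixed loci of high codimension. The component through the general point may then be rigid while its preimage still has large genus.

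\subsection{Further Discussions}

Some hypothesis is needed in Corollary \ref{corollary-CY}. A simple abelian variety of dimension at least two contains no elliptic curve, and the very general quintic threefold is not expected to be covered by elliptic curves \cite{Voisin}. We do not prove the conjectures of Lang and Kobayashi for such quintics, nor the Zariski density of rational curves in the varieties treated here.

Two preprints are used. The theorem of \cite{Xu} enters in Proposition \ref{proposition-existence}, and its very free form \cite{CT26} enters in Lemma \ref{lemma-very-free}. Neither is needed when $X$ is smooth and $K_Z\equiv0$.

\subsection{Plan of the Paper}

In Section \ref{section-twisted}, we study twisted curves through a very general point and construct the initial curve. Section \ref{section-positivity} proves the positivity of a descendant invariant. In Section \ref{section-recursion}, we remove the descendant and prove Theorems \ref{main-theorem} and \ref{theorem-odd} and the corollaries. Theorem \ref{theorem-chains} is proved in Section \ref{section-chains}.

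\section{Twisted Curves}\label{section-twisted}

From now on $Z$ is not uniruled. By \cite{BDPP}, $K_Z$ is pseudo-effective. We put
\[
\theta=1-\frac1r .
\]
We fix a projective embedding of $X$ and use it to measure degrees.

\subsection{Curves Through a Very General Point}

A \emph{twisted curve} will mean a nonconstant representable map $f:\cC\to\cX$, where $\cC$ is a smooth orbifold curve with coarse space $\mathbb P^1$. Let $\beta$ be its class. Suppose it has $j$ stacky points, with monodromies $s_1,\ldots,s_j$ and ages $\age_1,\ldots,\age_j$. We define the \emph{height} and the \emph{index} of $f$ by
\[
h(f)=\sum_{i=1}^j s_i,\qquad k(f)=-K_Z\cdot\beta+\sum_{i=1}^j(1-\age_i)-2 .
\]
The height is divisible by $r$, because the $s_i$ are the local monodromies of the cyclic cover $\cC\times_{\cX}Z\to\mathbb P^1$. Each age is at least $1/r$.

\begin{lemma}\label{lemma-free}
There is a subset $V\subset X$, the complement of countably many proper closed subsets, whose points have trivial stabilizer and the following properties. Let $f$ be a twisted curve and let $p\in\cC$ satisfy $f(p)=x\in V$.
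\begin{enumerate}[(a)]
\item The moduli space of pointed twisted curves sending the point to $x$ is unobstructed of dimension $k(f)$ at $(\cC,p,f)$.
\item The deformations of $f$ cover a dense subset of $X$. In particular, $K_Z\cdot\beta\geq0$.
\item We have $2\leq k(f)+2\leq\theta j$. Hence $j\geq3$, and $j\geq4$ if $r=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pointed twisted curves form countably many families. Stratify them into smooth pieces. By generic smoothness, the locus in each piece where the differential of the evaluation map is not surjective does not dominate $X$. Remove from $X$ the closures of the images of these loci, and the image of the fixed locus. This defines $V$.

Let $N$ be the pushforward to $\mathbb P^1$ of the cokernel of $T_{\cC}(-\Sigma)\to f^*T_{\cX}$, where $\Sigma$ is the divisor of stacky points. The deformation and obstruction spaces of $f$ are $H^0(N)$ and $H^1(N)$. Those of the pointed problem in (a) are $H^0(N(-p))$ and $H^1(N(-p))$. Since $x\in V$, the sheaf $N$ is generated by global sections at $p$. Its locally free part is therefore a sum of line bundles of nonnegative degree, and $H^1(N(-p))=0$. Orbifold Riemann-Roch \cite{AGV} gives
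\[
\chi(N(-p))=\Big(-K_Z\cdot\beta-\sum_i\age_i\Big)-(2-j)=k(f).
\]
This proves (a). The same vanishing shows that the evaluation map is smooth, which gives (b). Part (c) follows from (a), (b) and $1-\age_i\leq\theta$.
\end{proof}

\begin{lemma}\label{lemma-components}
Consider a genus zero twisted stable map to $\cX$.
\begin{enumerate}[(a)]
\item The stacky points of any one component correspond to pairwise disjoint nonempty sets of twisted markings. The monodromy at each of these points is congruent modulo $r$ to the sum of the monodromies in its set.
\item Suppose that the image contains $x\in V$, and that the map is nonconstant or has a twisted marking. Then some component is a twisted curve through $x$, and the number $j$ of twisted markings satisfies $\theta j\geq 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
To a marking on the component we assign the marking itself. To a node we assign the twisted markings on the subtree beyond it. Monodromies add up to zero modulo $r$ on every component, and they are opposite on the two branches of a node. This gives (a).

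A map through $x$ with a twisted marking is nonconstant, since $x$ has trivial stabilizer. Its image is connected, so a nonconstant component passes through $x$. Now apply (a) and Lemma \ref{lemma-free}(c).
\end{proof}

\subsection{Flexible Curves}

\begin{definition}
A twisted curve $f$ that meets $V$ is \emph{flexible} if
\[
k(f)+2\geq\theta\, h(f).
\]
\end{definition}

Let $X^\circ\subset X$ be the complement of the image of the fixed components of codimension at least two. This is the smooth locus of $X$. Let $C\to X^\circ$ be a rational curve that meets $V$ and is transverse to $D$. It lifts to a twisted curve with $j=D\cdot C$ stacky points. By Convention \ref{convention}, they all have monodromy $1$ and age $1/r$. Hence
\begin{align}\label{transverse-index}
k(f)+2=-K_Z\cdot C+\theta\, h(f),
\end{align}
and the lift is flexible if $K_Z\cdot C\leq 0$.

We recall that a general deformation of a free rational curve in a smooth variety avoids any given closed subset of codimension two \cite[II.3.7]{Kollar}. It is also transverse to any given reduced divisor. Indeed, the evaluation map is smooth, so the preimage of the divisor in the universal curve is reduced, and generic smoothness applies.

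\begin{theorem}[\cite{Xu}, Theorem 1.1; \cite{CT26}, Corollary 6.2]\label{theorem-Xu}
The smooth locus of a positive-dimensional klt Fano variety contains a free rational curve, and even a very free one.
\end{theorem}

\begin{proposition}\label{proposition-existence}
If $K_Z-\epsilon R$ is not pseudo-effective for any $\epsilon>0$, then a flexible curve exists.
\end{proposition}

\begin{proof}
Put $\Delta=\theta D$. The pair $(X,\Delta)$ is $\mathbb Q$-factorial and klt. For rational $0<\epsilon<1$, the divisor $K_X+(1-\epsilon)\Delta$ pulls back to $K_Z-\epsilon(r-1)R$, so it is not pseudo-effective. By \cite[Corollary 1.3.3]{BCHM}, a minimal model program for it ends with a birational contraction $X\dashrightarrow X'$ to a Mori fibre space. Let $F$ be a general fibre and let $\Delta_F$ be the restriction to $F$ of the transform of $\Delta$. Since the relative Picard number is one, $F$ is a klt Fano variety and
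\[
\Delta_F\equiv -cK_F,\qquad 0\leq c<\frac1{1-\epsilon}.
\]

We claim that $c\leq1$ for small $\epsilon$. This argument is standard; compare \cite[Section 8]{DHP}. The pair $(F,(1-\epsilon)\Delta_F)$ is klt. By the ascending chain condition for log canonical thresholds \cite[Theorem 1.1]{HMX}, $(F,\Delta_F)$ is log canonical for small $\epsilon$. If $c>1$, then $(F,c^{-1}\Delta_F)$ is a numerically trivial log canonical pair whose coefficient lies strictly between $(1-\epsilon)\theta$ and $\theta$. By \cite[Theorem 1.5]{HMX}, the coefficients of such pairs of dimension at most $n$ cannot form a strictly increasing sequence. The claim follows.

By Theorem \ref{theorem-Xu}, the smooth locus of $F$ contains a free rational curve. It is also free in the smooth locus of $X'$. Outside a closed subset of codimension at least two, $X'$ is isomorphic to an open subset of $X^\circ$. A very general deformation $C$ of the curve therefore lies in $X^\circ$, is transverse to $D$, and meets $V$. It satisfies
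\[
K_Z\cdot C=(K_F+\Delta_F)\cdot C=(1-c)K_F\cdot C\leq0 .
\]
By (\ref{transverse-index}), its lift is flexible.
\end{proof}

\section{Positivity}\label{section-positivity}

Let $f$ be a flexible curve through $x\in V$, with class $\beta$, degree $d$, index $k$, height $h$ and $j$ stacky points. Let $\mathbf 1_1,\ldots,\mathbf 1_j$ be the fundamental classes of the inertia components determined by these points. In this section we study the invariant
\begin{align}\label{invariant-flexible}
I(f):=\left\langle\tau_k(\pt),\mathbf 1_1,\ldots,\mathbf 1_j\right\rangle_\beta .
\end{align}
Let $M$ be the fibre of $\on{ev}_0$ over $x$ in the corresponding moduli space. Its virtual class has dimension $k$, and $I(f)$ is a positive multiple of $\int_{[M]^{\on{vir}}}\psi_0^k$. Let $M^\circ\subset M$ be the open locus where the domain is smooth.

For a map in $M$, the \emph{root} is the component $\cC_0$ that carries the marking $p_0$. We write $f_0$ for the restriction of the map to it. The \emph{branches} are the connected components of the union of the other components.

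\subsection{The Contraction Map}

We use the contraction of Givental \cite{Givental} from stable maps to tuples of polynomials; see also \cite[Lemma 2.6]{LLY}. Choose coordinates on $\mathbb P^N\supset X$ with $x=[1:0:\cdots:0]$. Choose a coordinate $t$ on the coarse root with $t(p_0)=\infty$. A map in $M$ determines
\begin{itemize}
\item polynomials $P_0,\ldots,P_N$ in $t$, with $P_0$ monic of degree $d$ and $\deg P_i<d$ for $i>0$. They define the map on the root, and they have a common zero at the node of each branch, of order equal to the degree of that branch;
\item the coordinates $t_1,\ldots,t_j$ of the twisted markings after the branches are contracted to their nodes.
\end{itemize}
We translate $t$ so that the zeros of $P_0$ add up to zero. Then $t$ is determined by the nonzero cotangent vector $d(1/t)$ at $p_0$. Rescaling $t$ acts with positive weights on the $t_i$ and on the coefficients of $t^0,\ldots,t^{d-1}$ in the polynomials.

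These data do not all vanish. Otherwise the root would be contracted and would have only the special points $0$ and $\infty$, contradicting stability. We obtain a morphism to a weighted projective stack,
\[
\rho:M\to\mathcal P,\qquad \rho^*c_1(\mathcal O(1))=\psi_0 .
\]

\subsection{The Boundary}

\begin{proposition}\label{proposition-boundary}
Either $I(f)>0$, or there is a map in $M\setminus M^\circ$ and an integer $e\geq0$ such that $f_0$ is nonconstant and
\begin{align}\label{root-inequalities}
k(f_0)\geq k-e,\qquad \theta\,h(f_0)\leq\theta h-2e .
\end{align}
In the second case $f_0$ is flexible.
\end{proposition}

\begin{proof}
By Lemma \ref{lemma-free}(a), $M^\circ$ is nonempty and unobstructed of dimension $k$. The virtual class of $M$ is therefore the class of the closure of $M^\circ$ plus a class supported on $M\setminus M^\circ$. The map $\rho$ is quasi-finite on $M^\circ$. If $\dim\rho(M\setminus M^\circ)<k$, it follows that $\rho_*[M]^{\on{vir}}$ is a nonzero effective cycle. Since $\mathcal O(1)$ is ample, $I(f)>0$.

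Otherwise, there is an irreducible locally closed family $B\subset M\setminus M^\circ$, with constant dual graph and discrete data, such that $\dim\rho(B)\geq k$. After a finite cover of $B$ we may label the branches. Call a branch \emph{moving} if its node maps into $V$ for a very general member of $B$. Let $e$ be the number of moving branches. The nodes of the remaining branches map into one fixed closed subset $W\subset X\setminus V$.

By stability, each branch is nonconstant or has a twisted marking. By Lemma \ref{lemma-components}(b), each moving branch carries at least $2/\theta$ twisted markings. Its node is not stacky.

Suppose that the root is contracted. Then it carries no twisted marking, and every branch is moving. The value of $\rho$ depends only on the positions of the $e$ nodes up to affine transformations. Flexibility gives $2e\leq\theta h\leq k+2$. Hence
\[
\dim\rho(B)\leq e-2\leq\frac k2-1<k,
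\]
a contradiction.

Thus $f_0$ is a twisted curve through $x$, and $f_0^{-1}(W)$ is finite. The value of $\rho$ is determined, up to finitely many choices, by $(\cC_0,p_0,f_0)$ and the positions of the $e$ moving nodes. Lemma \ref{lemma-free}(a) gives $k\leq k(f_0)+e$. By Lemma \ref{lemma-components}(a), $h(f_0)$ is at most the sum of the monodromies of the markings that do not lie on moving branches. This proves (\ref{root-inequalities}). Finally,
\[
k(f_0)+2\geq k+2-e\geq\theta h-e\geq\theta\,h(f_0)+e,
\]
so $f_0$ is flexible.
\end{proof}

\begin{corollary}\label{corollary-positive}
If a flexible curve exists, then $I(f)>0$ for some flexible curve $f$.
\end{corollary}

\begin{proof}
Among flexible curves of minimal degree, choose $f$ with the fewest stacky points. In the second case of Proposition \ref{proposition-boundary}, the flexible curve $f_0$ must have the same degree as $f$. Then every branch is contracted, so it carries at least two markings. There is at least one branch, so $f_0$ has fewer stacky points than $f$. This is a contradiction.
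\end{proof}

\section{From Descendant to Primary Invariants}\label{section-recursion}

\subsection{The Recursion}

Let $\{\phi_\alpha\}$ be a basis of insertions that contains the unit $\mathbf 1$, and let $\{\phi^\alpha\}$ be the dual basis. The dual of $\mathbf 1$ is a multiple of $\pt$. For $k\geq1$ and $m\geq 2$, the genus zero topological recursion relation \cite[Section 2.5]{Tseng} reads, up to Koszul signs,
\begin{align}\label{TRR}
\left\langle\tau_k(\pt),\gamma_1,\ldots,\gamma_m\right\rangle_\beta=
\sum\left\langle\tau_{k-1}(\pt),\phi_\alpha,\gamma_{S^c}\right\rangle_{\beta_1}
\left\langle\phi^\alpha,\gamma_S\right\rangle_{\beta_2}.
\end{align}
The sum is over $\alpha$, over splittings $\beta=\beta_1+\beta_2$, and over subsets $S\subset\{1,\ldots,m\}$ containing $1$ and $2$. Unstable terms are zero.

For an integer $a\geq0$, put $w(a)=a-\lfloor a/r\rfloor$. The function $w$ is nondecreasing, and
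\begin{align}\label{weight-properties}
w(a-1)=w(a)-1\ \text{ if } r\nmid a,\qquad w(a+b)=w(a)+w(b)\ \text{ if } r\mid b .
\end{align}

Consider a nonzero invariant (\ref{invariant}) with $\beta\neq0$, and let $s_i$ be the monodromy of $\gamma_i$. Its moduli space is proper and maps onto $X$ under $\on{ev}_0$. By Lemma \ref{lemma-components}(b), there are at least three twisted insertions, and at least four if $r=2$. We define
\[
a=\sum_i s_i-\max_i s_i .
\]
Since $r$ divides $\sum_i s_i$, it does not divide $a$. We call the invariant \emph{flexible} if no $\gamma_i$ is a multiple of $\mathbf 1$ and
\[
w(a)\leq k+2 .
\]
If $f$ is a flexible curve and $I(f)\neq0$, then $I(f)$ is flexible, because
\[
w(a)\leq w(h(f))=\theta\,h(f)\leq k(f)+2 .
\]

\begin{lemma}\label{lemma-descent}
If a flexible invariant exists, then a primary flexible invariant exists.
\end{lemma}

\begin{proof}
Take a flexible invariant with $k$ minimal, and suppose that $k\geq1$. Order the insertions so that $s_1$ is maximal and $s_2\neq0$. Choose a nonzero term on the right-hand side of (\ref{TRR}).

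In this term $\beta_1\neq0$. Indeed, if $\beta_1=0$, then stability forces $S^c\neq\emptyset$. The first factor then involves only constant maps to a general point, so the insertions in $S^c$ would be multiples of $\mathbf 1$.

Put $b=\sum_{i\notin S}s_i$. Then $b\leq a-s_2\leq a-1$. There are two cases.

\begin{description}
\item[Case I] $\phi_\alpha\neq\mathbf 1$. The number $a'$ attached to the first factor is at most $b$. By (\ref{weight-properties}),
\[
w(a')\leq w(a-1)=w(a)-1\leq (k-1)+2 .
\]
The first factor is therefore flexible.

\item[Case II] $\phi_\alpha=\mathbf 1$. By the string equation, $k\geq2$ and the first factor equals $\langle\tau_{k-2}(\pt),\gamma_{S^c}\rangle_{\beta_1}$. In particular $r\mid b$. The second factor has a point insertion and twisted insertions. By Lemma \ref{lemma-components}(b), it has at least three twisted insertions, and at least four if $r=2$. Hence $a-b\geq2$, and $a-b\geq3$ if $r=2$. In both situations $w(a-b)\geq2$. By (\ref{weight-properties}),
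\[
w(b)=w(a)-w(a-b)\leq (k-2)+2 .
\]
The invariant $\langle\tau_{k-2}(\pt),\gamma_{S^c}\rangle_{\beta_1}$ is therefore flexible.
\end{description}
Both cases contradict the minimality of $k$.
\end{proof}

\subsection{Proofs of Theorems \ref{main-theorem} and \ref{theorem-odd}}

Suppose that $K_Z-\epsilon R$ is not pseudo-effective for any $\epsilon>0$. Proposition \ref{proposition-existence}, Corollary \ref{corollary-positive} and Lemma \ref{lemma-descent} give a nonzero primary invariant with $\beta\neq 0$, $w(a)\leq2$ and $r\nmid a$.

If $r=2$, then $a\leq3$. There are $a+1$ twisted insertions, and there are at least four, so there are exactly four. If $r$ is odd, then $a\leq2$. There are at least three twisted insertions, so there are exactly three, of monodromies $1,1,r-2$. This proves that (i) implies (ii) in Theorem \ref{main-theorem}, and it proves the first assertion of Theorem \ref{theorem-odd}.

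Now suppose that a primary invariant with these twisted insertions is nonzero. For every $x\in V$, its moduli space contains a map through $x$. Let $f$ be a nonconstant component through $x$. By Lemmas \ref{lemma-free}(c) and \ref{lemma-components}(a), the monodromies of $f$ are exactly $1,1,1,1$ if $r=2$, and $1,1,r-2$ if $r$ is odd.

The curve $\cC\times_{\cX}Z$ maps equivariantly to $Z$, and its image contains all points over $x$. For $r=2$ it is a double cover of $\mathbb P^1$ with four branch points. This is an elliptic curve on which $\sigma$ acts as $-1$. For odd $r$ it is isomorphic to $C_r$. Such maps form countably many families, so one family dominates $Z$. This proves that (ii) implies (iii). For odd $r$, cutting the base of the family down to dimension $n-1$ completes the proof of Theorem \ref{theorem-odd}.

Finally, assume (iii). A map $u$ through a point over $V$ gives a twisted curve $[E/\pm1]\to\cX$ with four stacky points. Both inequalities in Lemma \ref{lemma-free}(c) are then equalities. Hence $K_Z\cdot u_*[E]=0$, and all four ages equal $1/2$. Thus $u(E)$ meets $R$ and is not contained in it, so
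\[
(K_Z-\epsilon R)\cdot u_*[E]<0 .
\]
By Lemma \ref{lemma-free}(b), the curve moves in a covering family. This proves (i).\qed

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{corollary-CY}]
The variety $Y$ is not uniruled. In both cases it has a birational involution. In case (b), we first replace $Y$ by a terminalization \cite[Corollary 1.4.4]{BCHM}. An equivariant resolution of the graph of the involution gives a smooth projective $Z$ with a regular involution and a birational morphism $\mu:Z\to Y$.

We claim that $R$ has a component which is not $\mu$-exceptional. In case (a) this is the hypothesis. In case (b), $K_Z$ is linearly equivalent to an effective integral divisor that contains every exceptional divisor. If the claim failed, $K_Z-R$ would be effective. This class is the pullback of $K_X$. By the Reid-Tai criterion, $X$ has canonical singularities, because a fixed component of codimension at least two has age at least one. Then $X$ would not be uniruled, contrary to the hypothesis.

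For an ample divisor $H$ on $Y$, the claim gives
\[
(K_Z-\epsilon R)\cdot(\mu^*H)^{n-1}=-\epsilon\, R\cdot(\mu^*H)^{n-1}<0 .
\]
Hence Theorem \ref{main-theorem} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary-big}]
A variety of general type is not covered by curves of genus at most one. Suppose that $Z$ is neither of general type nor uniruled. If $K_Z-\epsilon R$ were pseudo-effective for some $\epsilon>0$, then $K_Z$ would be big. Hence Theorem \ref{main-theorem} applies.
\end{proof}

\section{Chains of Elliptic Curves}\label{section-chains}

In this section we prove Theorem \ref{theorem-chains}. Thus $r=2$ and $K_Z\equiv0$. The height of a twisted curve is its number $j$ of stacky points, and a twisted curve meeting $V$ is flexible exactly when $k(f)+2=j/2$.

\subsection{A Quotient Fibration}

\begin{lemma}\label{lemma-very-free}
Under the hypotheses of Theorem \ref{theorem-chains}, $X^\circ$ contains a very free rational curve.
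\end{lemma}

\begin{proof}
This is clear if $X$ is smooth and rationally connected. Suppose that $R$ is big. For small rational $\delta>0$, the pair $(X,(\frac12+\delta)D)$ is klt, and its log canonical class is numerically equivalent to the big class $-2\delta K_X$. By \cite{BCHM} it has a log canonical model $X'$. This model is a klt Fano variety, and $X\dashrightarrow X'$ is a birational contraction. By Theorem \ref{theorem-Xu}, the smooth locus of $X'$ contains a very free curve. A general deformation of it lies in $X^\circ$.
\end{proof}

Call an irreducible curve in $X$ \emph{small} if it is the image of a twisted curve with at most four stacky points. Every component of its preimage in $Z$ has genus at most one. By Lemma \ref{lemma-components}(a), the small curves are exactly the components of the images of nonconstant genus zero stable maps with at most four twisted markings. These maps form countably many proper families of connected curves.

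We apply the quotient theorem of Campana \cite{Campana}, in the form given in \cite[IV.4.16--IV.4.17]{Kollar}, to these families. It provides a dense open set $U\subset X$ and a proper morphism
\[
\pi:U\to Q
\]
whose very general fibre is an equivalence class for the relation of being joined by a chain of small curves.

Suppose that $\dim Q>0$. Choose a very general point $x\in V\cap U$, and let $F$ be the fibre through it. Every small curve that meets $F$ lies in $F$. By Lemma \ref{lemma-very-free} and (\ref{transverse-index}), some flexible curve through $x$ is not contained in $F$. Let $f$ be such a curve of minimal degree, with class $\beta$, index $k$ and $j$ stacky points.

The curve $f$ is not contracted by $\pi$. Choose a divisor in $Q$ that meets the image of this curve and misses the point $\pi(F)$. Let $H$ be the closure in $X$ of its preimage. Then $H$ is $\mathbb Q$-Cartier, $H\cap F=\emptyset$ and $H\cdot\beta>0$. Therefore
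\begin{align}\label{horizontal}
\text{no stable map of class $\beta$ has image contained in $F$.}
\end{align}

\begin{lemma}\label{lemma-horizontal-positive}
We have $I(f)>0$.
\end{lemma}

\begin{proof}
Otherwise, take the map given by Proposition \ref{proposition-boundary}. Let $j_0$ be the number of stacky points of its root. By Lemma \ref{lemma-free}(c) and (\ref{root-inequalities}),
\[
\frac{j_0}2\geq k(f_0)+2\geq\frac j2-e\geq\frac{j_0}2+e .
\]
Hence $e=0$ and $j_0=j$. Every branch therefore carries at most one marking. It follows that every branch is nonconstant and that its image is a connected union of small curves.

In particular, the flexible curve $f_0$ has smaller degree than $f$, so it lies in $F$. The branches then lie in $F$ as well. This contradicts (\ref{horizontal}).
\end{proof}

\subsection{Proof of Theorem \ref{theorem-chains}}

We expand $I(f)$ as a sum over rooted trees. The relation (\ref{TRR}) comes from writing $\psi_0$ as the boundary divisor that separates $p_0$ from two chosen markings. We apply this identity repeatedly at the vertex carrying $p_0$, each time choosing two of its twisted special points. We stop when this vertex has no power of $\psi_0$ or no twisted special point left. Its number of twisted special points is always even, so the procedure is well defined.

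By the splitting axiom \cite{AGV}, $I(f)$ becomes a linear combination of integrals over spaces of stable maps glued along rooted trees. Choose a tree with nonzero integral. Its space contains a map sending $p_0$ to $x$. Expanding the diagonals, we can label the edges by dual pairs of insertions so that the invariant at every vertex is nonzero.

We claim that every vertex has at most four twisted special points. For an insertion $\gamma$, let $\deg\gamma$ be half of its Chen-Ruan degree, and put
\[
c(\gamma)=1-\deg\gamma .
\]
Then $c(\gamma)\leq1$, and $c(\gamma)\leq\frac12$ if $\gamma$ is twisted. The original insertions $\mathbf 1_i$ have $c=\frac12$.

A vertex other than the root carries a primary invariant $\langle\phi^\alpha,\gamma_S\rangle$. Here $\phi^\alpha$ labels the edge towards the root, and the inputs $\gamma_S$ include at least two twisted insertions. The class $\phi_\alpha$ is an input of the next vertex. Since $K_Z\equiv0$, the dimension constraint is
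\begin{align}\label{dimension-constraint}
c(\phi_\alpha)=\sum_{i\in S}c(\gamma_i)-1 .
\end{align}
We show by induction from the leaves that all inputs have $c\geq0$, and that twisted inputs have $c=\frac12$. Assume this for $\gamma_S$, and let $l\geq2$ be the number of twisted inputs. Then (\ref{dimension-constraint}) gives $c(\phi_\alpha)\geq\frac l2-1\geq0$.
\begin{itemize}
\item If $l$ is even, then $\phi_\alpha$ is untwisted, and $c(\phi_\alpha)\leq1$ gives $l\leq4$.
\item If $l$ is odd, then $\phi_\alpha$ is twisted, so $l=3$ and $c(\phi_\alpha)=\frac12$.
\end{itemize}
This completes the induction and proves the claim away from the root. If the root has twisted inputs, then its invariant is primary. Its dimension constraint is $\sum_i c(\gamma_i)=2$, so it has at most four twisted inputs. The claim follows.

We have obtained a stable map of class $\beta$ through $x$ whose image is a connected union of small curves. This image lies in $F$, contradicting (\ref{horizontal}). Hence $Q$ is a point, and any two points of $X$ are joined by a chain of small curves.

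The divisor $R$ is nonempty, because a very free curve in $X^\circ$ has positive degree against $D\equiv-2K_X$. Fix $z_0\in R$. Given $z\in Z$, join the images of $z$ and $z_0$ by a chain of small curves. Its preimage in $Z$ is connected, since $\sigma$ permutes its connected components transitively and fixes $z_0$. It contains $z$, and its components have genus at most one. This proves the first assertion.

The Kobayashi pseudodistance vanishes on rational and elliptic curves, and holomorphic maps do not increase it. It therefore vanishes on $Z$.\qed

\end{document}
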